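# Hardness of circuit minimization: truth tables, circuits and ReLU networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Minimum Circuit Size Problem, for total single-output functions and unrestricted circuits, is not in P unless FPT = W[1]. Under the Exponential Time Hypothesis it has no $N^{o(\log\log N)}$-time algorithm. We also prove that minimizing a given Boolean circuit is $\Sigma_2^P$-complete. Both results follow from a theorem that packs many functions into one with an exact additive overhead and few new variables. An analogous argument shows that exact ReLU network synthesis from a parameter multiset is $\Sigma_2^P$-complete, which answers a question of Myrisiotis.

## 1. Introduction

How hard is it to find a smallest network with a prescribed behaviour? Myrisiotis [My] studies this question for ReLU networks whose parameters must come from a given multiset. When the target is a Boolean circuit, he uses the multiset constraint to prove $\Sigma_2^P$-completeness. Behind that work stand two classical problems with no such constraint. Write $C(f)$ for the minimum size of a circuit for $f$.

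- **MCSP.** Given the $N$-bit truth table of $f$ and an integer $s$, is $C(f)\le s$?
- **Minimum Equivalent Circuit.** This is the same question with $f$ given by a circuit. The variant **Minimum Circuit** asks whether the given circuit has no smaller equivalent.

Gates have fan-in at most two. Our results hold for each of the three standard size measures:

1. gates $\wedge,\vee,\oplus$ with free negations, that is, the full binary basis $B_2$;
2. gates $\wedge,\vee$ with free negations;
3. gates $\wedge,\vee,\neg$, all counted.

### Previous results

MCSP is hard if one-way functions exist [KC], and it is hard for statistical zero knowledge [AD]. It is NP-hard relative to a random oracle [I23]. It is also NP-hard under quasipolynomial reductions, given cryptographic and circuit lower bound assumptions [HI].

Hardness based only on the worst-case difficulty of SAT was known for variants. The multi-output version [ILO] and the partial-function version [Hi] are NP-hard under randomized reductions. Under the Exponential Time Hypothesis (ETH), the partial-function version [I20] and the formula version [I21] are not in P. ETH-hardness of MCSP itself is described as a major open problem in [CDJ].

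Minimizing a given DNF is $\Sigma_2^P$-complete [U01]. For general formulas, Buchfuhrer and Umans [BU] proved completeness under Turing reductions, and Jaakkola [Ja] recently proved it under many-one reductions. For circuits, coNP-hardness is easy, but completeness at the second level has remained open; see [Pa, §17.2] and [BU].

Synthesis of a ReLU target on all real inputs from a parameter multiset is DP-hard and lies in $\Sigma_2^P$ [My]. Its exact complexity is Open Problem 1 of [My].

### New results

**Theorem 1.** There is a deterministic algorithm that takes a graph on $v$ vertices and integers $k\ge2$, $T\ge5$, and runs in time $2^{O(T(\log v+2^k))}$. It outputs an integer $\Delta$ and the truth tables of two total single-output functions $\varphi,F$ such that, in each measure:

- if the graph has a $k$-clique, then $C(F)\le C(\varphi)+\Delta+4$;
- otherwise, $C(F)\ge C(\varphi)+\Delta+T$.

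Consequently, **MCSP is not in P unless FPT = W[1]**, and **under ETH it has no $N^{o(\log\log N)}$-time algorithm**. Both conclusions also hold for approximating $C(f)$ within any additive constant.

**Theorem 2.** **Minimum Equivalent Circuit is $\Sigma_2^P$-complete and Minimum Circuit is $\Pi_2^P$-complete** under polynomial-time many-one reductions, in each measure and for monotone circuits. More precisely, fix $\varepsilon>0$. Given a monotone circuit with $s$ gates, it is $\Sigma_2^P$-hard to distinguish between the following cases:

- some equivalent monotone circuit has at most $s-s^{1-\varepsilon}$ gates;
- every equivalent circuit over $B_2$ has at least $s$ gates.

**Theorem 3.** Given a rational ReLU network, a multiset of rationals and a bound on the number of neurons, it is $\Sigma_2^P$-complete under many-one reductions to decide whether some network within the bound, using each supplied number at most once, computes the same function on all real inputs.

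Theorem 1 gives a Turing reduction. It does not show that MCSP is NP-hard.

### Method

The new tool is Theorem 5. We feed a function $g$ into an alternating chain of ORs and ANDs with fresh variables. Any circuit for the result must either compute $g$ at some node or pay a penalty proportional to the length of the chain. The proof is local, so it applies even when the rest of the circuit is large and of unknown structure.

We combine this with several known ideas. Making every gate of a circuit an output comes from [ILO]. Asking the oracle for the complexity of an auxiliary function comes from [BU, I21]. The partial function in Lemma 9 is adapted from [I20]. The choice gadget in Section 6 is a succinct covering construction, as in [U99, My].

## 2. Conventions

Constants are free. From now on *gate* means binary gate, and a *node* is a variable, a constant or a gate. Each gate has two incoming *wires*, each coming from a node, possibly through negations. The output is likewise taken from an *output node*. The fan-out $d(v)$ is the number of wires leaving $v$.

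A gate that is constant, or has a constant input, can be *eliminated*. We replace it by a constant, by its other input or, for $\oplus$ only, by the free negation of its other input. In each measure this lowers the size by at least one. The output is unchanged, and every function computed at a node is still computed at a node, up to negation.

A set $Z$ of variables and gates is *closed* if it contains every gate whose two wires both come from $Z$. For such a set, let

- $\ell$ be its number of variables and $Z_g$ its set of gates;
- $B$ be the set of gates outside $Z$ that receive a wire from $Z$;
- $I$ be the number of wires entering $Z$ from outside;
- $X=\sum_{v\in Z}(d(v)-1)$.

The number of wires leaving nodes of $Z$ equals both $\ell+|Z_g|+X$ and $2|Z_g|-I+|B|$. Hence
$$|Z_g|+|B|=\ell+I+X. \tag{1}$$

Finally, $C(\varphi;G)$ denotes the minimum size of a circuit that outputs $\varphi$ and computes every function in the set $G$ at some node, up to negation.

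## 3. Packing many functions into one

For even $L$, define the *chain*
$$H(g,y)=\bigl(\cdots(((g\vee y_1)\wedge y_2)\vee y_3)\cdots\bigr)\wedge y_L .$$
Call $y_i$ *active* if $y_i=i\bmod 2$, and *idle* otherwise. If all $y_i$ are idle, then $H=g$. Otherwise $H=i\bmod 2$, where $i$ is the largest active index. In particular, $y_L=0$ forces $H=0$.

Fix a function $\varphi$. A circuit *solves* the task $(E,G)$ if it outputs $\varphi\oplus E$ and, for each $g\in G$, has a node that equals $g$ throughout $E^{-1}(0)$ or equals $\neg g$ throughout $E^{-1}(0)$. We choose one such node for each $g$, and call these nodes and the output node *marked*. Let $c(E,G)$ be the minimum size of a solution. Thus $c(0,G)=C(\varphi;G)$.

**Lemma 4.** Let $\varphi,E,g$ and the members of $G$ be functions of $x$. Suppose that $\varphi\oplus E$ is nonconstant and that every member of $G\cup\{g\}$ is nonconstant on $E^{-1}(0)$. Let $t\ge0$ be an integer and let $L=10t+20$. Then
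$$c\bigl(E\vee H(g,y),\,G\bigr)\ \ge\ L+1+\min\bigl\{c(E,G\cup\{g\}),\ c(E,G)+t\bigr\}.$$

**Proof.** Let $K$ be a minimum solution of the task on the left, with output $F$. By minimality, every unmarked gate has positive fan-out. We use the following observation repeatedly.

$(*)$ Choose $y(x)$ so that $H(g(x),y(x))=0$ for all $x$. On the inputs $(x,y(x))$, the marked nodes take the values required by the task $(E,G)$. In particular, no marked node is constant on these inputs.

Taking $y(x)=0$ shows that no $y_i$ is marked.

*Step 1: subfunctions.* For $i<j$, the four settings of $(y_i,y_j)$ give three subfunctions of $F$:

- $F_\emptyset$, when both variables are idle;
- $F_i$, when only $y_i$ is active;
- $F_j$, for the two settings in which $y_j$ is active.

These subfunctions are distinct. Indeed, on $E^{-1}(0)$ we have $F=\varphi\oplus H$. With the other chain variables idle, $H$ equals $g$, $i\bmod2$ and $j\bmod2$, respectively. This separates $F_\emptyset$ from the other two. It also separates $F_i$ from $F_j$ unless $i\equiv j\pmod2$, and in that case activating $y_{i+1}$ separates them.

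So $F$ depends on every $y_i$, and $d(y_i)\ge1$. Moreover, two chain variables of fan-out one never feed the same gate, since they would then give at most two subfunctions.

Let $Y=\{y_1,\dots,y_{L-1}\}$, and let $Y_1$ consist of its members of fan-out one. For $y_i\in Y_1$, let $s_i$ be the gate it feeds, and call the other incoming wire of $s_i$ its *second wire*. Let $S$ be the set of these gates, so $|S|=|Y_1|$. Write $s_i\to s_j$ if $d(s_i)=1$ and the wire leaving $s_i$ is the second wire of $s_j$.

*Step 2: switching the chain off.* Let $Z$ be the smallest closed set containing $Y\cup S$. Use the notation of (1), and put $\tau=I+X$.

Set $y_L$ and all variables of $Y\setminus Y_1$ to $0$. For each $x$, go through $S$ in topological order and choose $y_i$ so that $s_i=1$ if $s_i$ is an OR gate, and $s_i=0$ otherwise. This is possible for all three gate types. The variables of $Y_1$ feed only $S$, so every gate of $Z$ is now constant as a function of $x$. By $(*)$, no gate of $Z$ is marked. Hence every node of $Z$ has positive fan-out.

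Replace the gates of $Z$ by these constants and eliminate the gates of $B$. By $(*)$ the resulting circuit solves $(E,G)$. So (1) gives
$$|K|\ge c(E,G)+L-1+\tau. \tag{2}$$

*Step 3: suppose there is no path $s_i\to s_j\to s_l$.* All terms of $X$ are nonnegative, so $|Y\setminus Y_1|\le X$. By (1),
$$|Z_g\setminus S|\le |Y|+\tau-|Y_1|\le X+\tau .$$
Call $s_j$ *initial* if there is no $s_i\to s_j$. The second wire of an initial gate has one of three sources:

- a node outside $Z$, which accounts for at most $I$ wires;
- a node of $Z$ of fan-out at least two, which accounts for at most $2X$ wires;
- a gate of $Z_g\setminus S$ of fan-out one, which accounts for at most $X+\tau$ wires.

So there are at most $I+3X+\tau\le4\tau$ initial gates. Every other gate of $S$ is preceded by an initial gate, and different gates have different predecessors. Therefore $|S|\le8\tau$ and $L-1\le9\tau$. This gives $\tau\ge t+2$, and (2) yields $|K|\ge c(E,G)+L+1+t$.

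*Step 4: the shape of a link.* We claim that if $s_i\to s_j$, then $s_j$ is an AND or OR gate and the active value of $y_j$ makes it constant. The idle value then makes it copy its second wire.

The variables $y_i,y_j$ influence the output only through $s_j$. If $s_j$ were an XOR gate, then $F|_{y_j=0}\oplus F|_{y_j=1}$ would not depend on $y_i$. The XOR of the subfunctions over the four settings of $(y_i,y_j)$ would then vanish. But this XOR is $F_\emptyset\oplus F_{\min(i,j)}\ne0$.

So $s_j$ is an AND or OR gate, and some value of $y_j$ makes it constant. With that value, both values of $y_i$ give the same subfunction. By Step 1 this happens only if $i<j$ and $y_j$ is active. The claim follows.

*Step 5: suppose there is a path $s_i\to s_j\to s_l$.* By Step 4, activating exactly one of $y_j,y_l$ fixes $s_l$ to a constant, whatever the other variables are. The two constants differ, because $F_j\ne F_l$.

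Now make all chain variables except $y_j,y_l$ idle. Let $u(x)$ be the value on the second wire of $s_j$. By acyclicity it does not depend on $y_j$ or $y_l$. When both are idle, $s_l$ computes a function $u'\in\{u,\neg u\}$.

Let $O_b(x)$ be the output when $s_l$ is replaced by the constant $b$. Each value of $b$ is obtained by activating one of $y_j,y_l$. So on $E^{-1}(0)$ we have $O_b=\varphi\oplus\theta(b)$, where $\theta(0),\theta(1)$ are $j\bmod2$ and $l\bmod2$ in some order. With both variables idle, we obtain
$$g(x)=\theta(u'(x))\qquad\text{for all }x\in E^{-1}(0).$$
Since $g$ is nonconstant there, $\theta$ is a bijection. Hence $j$ and $l$ have opposite parities, and $u$ equals $g$ throughout $E^{-1}(0)$ or equals $\neg g$ throughout it.

Let $r$ be the even member of $\{j,l\}$. Make $y_r$ active and all other chain variables idle. Then $H=0$, and the restricted circuit solves $(E,G\cup\{g\})$.

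Let $Z'$ be the smallest closed set containing $y_1,\dots,y_L$ and $s_r$. All its nodes are constant under this restriction. By $(*)$ they are unmarked, so they have positive fan-out. The second wire of $s_r$ carries the nonconstant function $u$ or $\neg u$, so it enters $Z'$ from outside. By (1) applied to $Z'$, at least $L+1$ gates can be eliminated. Thus $|K|\ge c(E,G\cup\{g\})+L+1$. ∎

Now let $g_1,\dots,g_m$ be nonconstant functions of $x$, with integer *prices* $t_1,\dots,t_m\ge0$. Their *packing over $\varphi$* is
$$F=\varphi\oplus\Bigl(e\vee\bigvee_{j=1}^mH(g_j,y^j)\Bigr),$$
where $e$ is a new variable and $y^j$ is a block of $10t_j+20$ new variables. Put $\Lambda=\sum_j(10t_j+21)$. Given the $g_j$, the expression in parentheses can be computed with $\Lambda$ AND and OR gates.

**Theorem 5 (packing).** In each measure,
$$C(F)\ \ge\ \Lambda+\min_{A\subseteq[m]}\Bigl(C\bigl(\varphi;\{g_j:j\in A\}\bigr)+\sum_{j\notin A}t_j\Bigr).$$

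**Proof.** Put $E_j=e\vee\bigvee_{i>j}H(g_i,y^i)$, so that $C(F)=c(E_0,\emptyset)$. The function $\varphi\oplus E_j$ depends on $e$. Every $x$ extends to a point of $E_j^{-1}(0)$, so each $g_i$ is nonconstant on that set. We may therefore apply Lemma 4 to $E_{j-1}=E_j\vee H(g_j,y^j)$ for $j=1,\dots,m$. Each application either adds $g_j$ to the task or gains $t_j$. At the end, setting $e=0$ gives $c(e,G)\ge C(\varphi;G)$. ∎

For example, take free negations, $\varphi=0$ and $t_j\ge C(g_j)$. Then $C(F)-\Lambda$ is exactly the multi-output complexity of $(g_1,\dots,g_m)$.

## 4. Keyed systems

The next lemma shows that certain extra outputs cannot profit from the unknown interior of a circuit for $\varphi$.

A *keyed system* over the base variables $x$ has *fresh* variables $z,w_0,\dots,w_q$, where $q\ge1$. The $w_i$ are called *keys*. The system consists of a set $G$ of functions and a function $h$ with the following properties.

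- **(K1)** Every member of $G$ vanishes when all fresh variables are $0$.
- **(K2)** Every member of $G$ depends on at least two variables and on at most one key. Different members depend on different sets of variables.
- **(K3)** The function $h$ depends on every key.

A *short formula* is a formula over $\wedge,\vee,\oplus,\neg$ with exactly $q+1$ leaves, one for each key. The leaf for $w_i$ is either $w_i$ itself or a member of $G$ that depends on $w_i$.

**Lemma 6.** Suppose that $\varphi$ and the members of $\mathcal F$ do not depend on the fresh variables. Then
$$C(\varphi;\mathcal F\cup G)\ge C(\varphi;\mathcal F)+|G|.$$
If $h$ has no short formula, then also
$$C(\varphi;\mathcal F\cup G\cup\{h\})\ge C(\varphi;\mathcal F)+|G|+q+1 .$$

**Proof.** Take a circuit for the left side. By (K2), the members of $G$ are computed at $|G|$ distinct gates. Let $W$ consist of these gates and the fresh variables. Setting the fresh variables to $0$ makes all of $W$ constant and preserves $\varphi$ and $\mathcal F$. This proves the first inequality.

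For the second, let $r$ be the node for $h$. It depends on at least two keys, so it is a gate outside $W$. Let $D$ be the set of gates that have a path to $r$ avoiding $W$, including $r$ itself. The wires entering $D$ determine $h$, and they come from $W$, from base variables or from constants. By (K2) and (K3), the number $\nu$ of wires from $W$ to $D$ is at least $q+1$, with at least one for each key.

Let $P\subseteq D$ be the smallest set containing every gate of $D$ whose two wires come from $W\cup P$. Let $Q$ be the set of gates of $D$ with exactly one wire from $W\cup P$. The restriction eliminates all of $P\cup Q$. Every gate of $P\setminus\{r\}$ sends a wire into $D$, so
$$2|P|+|Q|\ \ge\ \nu+|P\setminus\{r\}|.$$

If $r\notin P$, this gives $|P|+|Q|\ge q+1$.

If $r\in P$, then $P=D$ and $|P|\ge\nu-1\ge q$. Equality $|P|=q$ requires that $\nu=q+1$ and that every gate of $D\setminus\{r\}$ sends exactly one wire into $D$. Then $D$ gives a short formula for $h$, contrary to assumption.

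In both cases at least $q+1$ further gates are eliminated. ∎

Both Boolean reductions use the following construction. Let $\varphi$ be a function of $x$, let $\mathcal F$ be a set of nonconstant functions of $x$, and let $(G,h)$ be a keyed system. Assume that $\mathcal F$, followed by $G$, can be listed so that each member is the AND or OR of two functions chosen from the variables, $\varphi$ and earlier members.

Take $T$ copies of $(G,h)$ with the same base variables and disjoint fresh variables. Let $F$ be the packing over $\varphi$ of $\mathcal F$ and all these copies. Each copy of $h$ has price $q+1$, and every other function has price $3$. Put
$$\Delta=\Lambda+T(|G|+q).$$

**Proposition 7.** If $h$ has no short formula, then $C(F)\ge C(\varphi;\mathcal F)+\Delta+T$.

**Proof.** Take a minimizing set $A$ in Theorem 5. The missing functions of price $3$ can be added in the listed order, each with one gate and at most two negations. So we may assume that only copies of $h$ are missing from $A$. Remove the $T$ copies one at a time using Lemma 6. Each contributes at least $|G|+q+1$, where we count the price of $h$ if it is missing. ∎

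## 5. Proof of Theorem 1

A formula is *read-once* if each variable occurs in it at most once. A partial function $\gamma$ on $\{0,1\}^n$ is *sensitive* if, for every $i$, its domain contains two points that differ only in coordinate $i$ and have different values.

### From partial to total functions

**Lemma 8.** Let $n\ge2$. From the table of a sensitive partial function $\gamma$ and an integer $T\ge1$, one can compute in time $2^{O(Tn)}$ an integer $\Delta$ and the truth tables of total functions $\varphi,F$ such that:

- if $\gamma$ agrees with a monotone read-once formula, then $C(F)\le C(\varphi)+\Delta+4$;
- if $\gamma$ agrees with no read-once formula over $\wedge,\vee,\oplus,\neg$, then $C(F)\ge C(\varphi)+\Delta+T$.

**Proof.** The base variables are $a,b\in\{0,1\}^n$. Let $\varphi(a,b)=1$ exactly when $b$ has at most one nonzero entry and both $a$ and $a\vee b$ lie in the domain of $\gamma$.

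Take $q=n$ and $\mathcal F=\emptyset$. Writing AND as a product, let $G$ consist of
$$za_i,\qquad w_ib_i,\qquad A_i=za_i\vee w_ib_i\qquad(1\le i\le n),$$
together with $z\varphi$ and $A_0=w_0z\varphi$. Define
$$h=\begin{cases}\gamma(A_1,\dots,A_n)&\text{if }A_0=1,\\0&\text{otherwise.}\end{cases}$$
This function is total, because $A_0=1$ implies $(A_1,\dots,A_n)\in\{a,a\vee b\}$.

Property (K1) is clear, and (K2) holds because $\varphi$ depends on $b$. For (K3), choose $a$ and the unit vector $b=e_i$ so that $\gamma(a)$ and $\gamma(a\vee b)$ are defined and different. With $z=w_0=1$, the value of $h$ depends on $w_i$. In particular $h$ is not identically zero, so it also depends on $w_0$.

Form $F$ and $\Delta$ as in Section 4. Each copy has $3n+2$ chains of length $50$ and one chain of length $10n+30$. So $F$ has $O(Tn)$ variables, and the time bound follows.

Suppose that $\gamma$ agrees with a monotone read-once formula $R$. Then $h=A_0\wedge R(A_1,\dots,A_n)$, which costs at most $n$ gates. Start with an optimal circuit for $\varphi$ and add all the copies and chains, using at most $\Delta$ gates. The final XOR costs at most $4$. This proves the first assertion.

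For the second, by Proposition 7 it suffices to show that a short formula for $h$ yields a read-once formula agreeing with $\gamma$. Set $z=w_0=1$, $w_1=\dots=w_n=0$ and $b=0$, and let $a$ range over the domain of $\gamma$. The leaf for $w_0$ becomes $1$. The leaf for $w_i$ becomes $0$ or $a_i$. Finally, $h$ becomes $\gamma(a)$. Eliminating the constants gives the required formula. ∎

### From cliques to partial functions

**Lemma 9.** From a graph on $v$ vertices and $k\ge2$, one can compute a sensitive partial function $\gamma$ on $n=O(\log v+2^k)$ variables, in time $2^{O(n)}$, such that:

- if the graph has a $k$-clique, then $\gamma$ agrees with a monotone read-once formula;
- if $\gamma$ agrees with a read-once formula over $\wedge,\vee,\oplus,\neg$, then the graph has a $k$-clique.

**Proof.** Add isolated vertices so that the vertex set is $\{0,1\}^\ell$ with $1\le\ell=O(1+\log v)$. Put $P=[4]\times[\ell]$ and $Q=[4]\times\{0,1\}^k$.

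A *demand* is a pair of nonempty sets $I\subseteq P$ and $J\subseteq Q$. A map $\sigma:P\to Q$ *meets* it if $\sigma(I)\cap J\ne\emptyset$. We impose three families of demands.

1. For each $(c,i)\in P$, take $I=\{(c,i)\}$ and $J=\{c\}\times\{0,1\}^k$. These demands say that $\sigma(c,i)=(c,\sigma_c(i))$ for some $\sigma_c(i)\in\{0,1\}^k$.

2. For $c\ne c'$, $i\in[\ell]$ and $s\in\{0,1\}^k$, take $I=\{(c,i),(c',i)\}$ and $J=\{(c,s'):s'\ne s\}\cup\{(c',s)\}$. These demands say that $\sigma_1=\dots=\sigma_4$. Such a map encodes an arbitrary list of vertices $v_1,\dots,v_k$, where bit $i$ of $v_a$ is bit $a$ of $\sigma_1(i)$.

3. For $1\le a<b\le k$ and each ordered pair $(p,p')$ of equal or nonadjacent vertices, take
$$I=\{(1,i):p_i=0\}\cup\{(2,i):p_i=1\}\cup\{(3,i):p'_i=0\}\cup\{(4,i):p'_i=1\},$$
$$J=\{(1,s):s_a=1\}\cup\{(2,s):s_a=0\}\cup\{(3,s):s_b=1\}\cup\{(4,s):s_b=0\}.$$
This demand says that $(v_a,v_b)\ne(p,p')$.

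So some map meets all demands if and only if the graph has a $k$-clique.

Use variables $x_i$ for $i\in P$ and $y_j,z_j$ for $j\in Q$, so that $n=4\ell+2^{k+3}$. For each map $\sigma$, define the monotone read-once formula
$$R_\sigma=\bigvee_{j\in Q}\Bigl(z_j\wedge\bigl(y_j\vee\bigvee_{i:\sigma(i)=j}x_i\bigr)\Bigr).$$
Define $\gamma$ at the following points only:

- (a) $\gamma=\bigvee_jy_jz_j$ when $x=\mathbf 0$;
- (b) $\gamma=\bigvee_ix_i\vee\bigvee_jy_j$ when $z=\mathbf 1$;
- (c) $\gamma=0$ when $z=\mathbf 0$;
- (d) $\gamma=1$ at $(x,y,z)=(\mathbf 1_I,\mathbf 0,\mathbf 1_J)$, for each demand $(I,J)$.

Every $R_\sigma$ satisfies (a)–(c). Among these cases, a point of (d) can fall only under (b), where its value is also $1$. So $\gamma$ is well defined. It is sensitive by (a) and (b). Moreover, $R_\sigma$ satisfies (d) exactly when $\sigma$ meets all demands. It remains to show that every read-once formula $R$ satisfying (a)–(c) computes some $R_\sigma$. We may assume that $R$ has no constant leaves, so every subformula is nonconstant.

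*The formula has no XOR gate.* Suppose it has one, and consider the two subformulas feeding it. At the point $(\mathbf0,\mathbf0,\mathbf1)$ we have $R=0$. By (b), flipping one or two of the $x,y$ variables there gives $R=1$.

- Suppose both subformulas contain an $x$ or $y$ variable, and choose one in each. Flipping either alone changes $R$, so it flips its subformula. Flipping both then leaves the XOR gate unchanged, contradicting (b).
- Suppose exactly one subformula contains such a variable. Then flipping the XOR gate at this point changes $R$. The other subformula is a nonconstant function of $z$, so changing $z$ alone can make $R=1$. This contradicts (a).
- Suppose both subformulas contain only $z$ variables. Use the first argument at $(\mathbf0,\mathbf1,\mathbf0)$, where by (a) flipping one or two $z$ variables changes $R$.

*The formula is monotone.* Push all negations to the leaves. By (a) and (b), raising any given variable raises $R$ at some point. So no leaf is negated.

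*Identifying the function.* A *minterm* is a minimal set of variables whose setting to $1$ forces the value $1$. A *maxterm* is defined in the same way with $0$. In a monotone read-once formula, every minterm meets every maxterm in exactly one variable. This follows by induction on the formula; see [KLNSW].

By (a) and (c), the $z$ variables form a maxterm. By (a) and (b), the $x$ and $y$ variables together form another. So every minterm consists of one $z$ variable and one other variable. By (a), the minterms without an $x$ variable are exactly the sets $\{y_j,z_j\}$.

Since $R$ depends on $x_i$, some $\{x_i,z_j\}$ is a minterm. Suppose that $\{x_i,z_{j'}\}$ is another one. Setting all variables except $x_i,y_j,z_j,z_{j'}$ to $0$ leaves a monotone read-once formula for $y_jz_j\vee x_iz_j\vee x_iz_{j'}$. Here $\{x_i,z_j\}$ is both a minterm and a maxterm, which is impossible. So $j=\sigma(i)$ is unique, and $R=R_\sigma$. ∎

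### Conclusion of the proof

Lemmas 9 and 8 together give the algorithm of Theorem 1. Take $T=5$. An algorithm for MCSP determines $C(\varphi)$ and $C(F)$ by trying polynomially many thresholds, and so decides whether a $k$-clique exists. For an approximation algorithm with additive error $c$, take $T=4c+5$ instead.

If MCSP is in P, then $k$-Clique is solvable in time $2^{O(2^k)}v^{O(1)}$. Since $k$-Clique is W[1]-complete [DF], this gives FPT = W[1].

ETH implies that 3-SAT with $M$ clauses has no $2^{o(M)}$-time algorithm [IPZ]. Given such a formula, split its clauses evenly into $k=\lceil\frac12\log_2M\rceil$ groups. For each group, create a vertex for every assignment to its variables that satisfies it. Join compatible assignments from different groups. This graph has a $k$-clique exactly when the formula is satisfiable, and $\log v+2^k=O(M/\log M)$.

The reduction therefore takes time $2^{O(M/\log M)}$, and its truth tables have length $N\le2^{O(M/\log M)}$. An $N^{o(\log\log N)}$-time algorithm for MCSP would decide the formula in time $2^{o(M)}$. ∎

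## 6. Proof of Theorem 2

For membership, guess a smaller circuit and check equivalence universally.

For hardness, we reduce from the following $\Sigma_2^P$-complete problem [St]. Given a DNF formula $\psi$ on $n$ variables, is there $a\in\{0,1\}^p$ such that $\psi(a,b)=1$ for all $b\in\{0,1\}^{n-p}$? We call such an $a$ a *witness*. We may assume that $p\ge2$ and that $\psi$ contains no constants.

Introduce base variables $x_{i,0},x_{i,1}$ for $i\le n$, and put
$$U=\bigwedge_{i\le n}(x_{i,0}\vee x_{i,1}).$$
In $\psi$, replace each occurrence of the literal "variable $i$ equals $c$" by $x_{i,c}\vee r$, using a new base variable $r$ for every occurrence. Call the resulting monotone formula $\Psi$.

Write $U$ and $\Psi$ with binary gates, and let $\mathcal F$ be the set of functions computed at these gates. A gate of $\Psi$ depends on exactly those $r$ variables that lie below it, as setting $x=\mathbf0$ shows. The formula $U$ is read-once and contains no $r$ variable. So different gates depend on different sets of variables, each of size at least two. Hence $C(0;\mathcal F)\ge|\mathcal F|$.

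Take $\varphi=0$ and $q=p+1$. Let $G$ consist of
$$zx_{i,c},\qquad A_{i,c}=w_i\vee zx_{i,c}\qquad(1\le i\le p,\ c\in\{0,1\}),$$
together with $z\Psi$, $A_0=w_0\vee z\Psi$ and $A_*=w_{p+1}U$. Let
$$h=A_*\wedge(z\vee w_0\vee\dots\vee w_p).$$
Properties (K1)–(K3) hold by inspection.

Form $F$ and $\Delta$ as in Section 4. The displayed expression for $h$ has $q+1$ gates, so we obtain a monotone circuit for $F$ with
$$s=|\mathcal F|+\Delta+T$$
gates. The reduction outputs this circuit.

*Suppose $a$ is a witness.* We claim that
$$h=A_*\wedge\Bigl(A_0\vee\bigvee_{i\le p}A_{i,1-a_i}\Bigr). \tag{3}$$
It suffices to show that $U\le\Psi\vee\bigvee_{i\le p}x_{i,1-a_i}$. Suppose that $U=1$ and that $x_{i,1-a_i}=0$ for all $i\le p$. Then $x_{i,a_i}=1$ for all $i\le p$, and we can choose $b$ with $x_{p+j,b_j}=1$ for all $j$. Since $\psi(a,b)=1$, monotonicity gives $\Psi=1$.

Formula (3) has $q$ gates. Using it in every copy gives an equivalent monotone circuit with $s-T$ gates.

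*Suppose there is no witness.* Assume that $h$ has a short formula. For each $i\in[p]$, choose $a_i$ so that the leaf for $w_i$ is $w_i$ or $A_{i,1-a_i}$. Choose $b$ with $\psi(a,b)=0$.

Set $x_{i,c}=1$ exactly when coordinate $i$ of $(a,b)$ equals $c$. Set all $r$ variables and $w_0,\dots,w_p$ to $0$, and set $w_{p+1}=1$. Then $U=1$ and $\Psi=0$. Every leaf of the short formula is now independent of $z$, whereas $h=z$. This is a contradiction.

So $h$ has no short formula, and Proposition 7 gives $C(F)\ge s$ in each measure.

Finally, $s=O(T(|\psi|+n))$. Choosing $T=(|\psi|+n)^{O(1/\varepsilon)}$ large enough gives $T\ge s^{1-\varepsilon}$. The output circuit is minimum exactly when there is no witness, which proves both completeness statements. ∎

## 7. Proof of Theorem 3

Let $\rho(t)=\max\{0,t\}$. As in [My], each hidden neuron applies $\rho$ to an affine combination of the inputs and earlier neurons, and the output is affine. Membership in $\Sigma_2^P$ is [My, Theorem 5.2].

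Here the *size* of a network is its number of hidden neurons. A network is *integral* if all its weights and biases are integers. Its *lattice* is the set of integer combinations of $1$, its inputs and its hidden neurons. Since $\rho(q)=\rho(-q)+q$, we may *flip* a neuron from $\rho(q)$ to $\rho(-q)$, adjusting later weights, without changing the size or the lattice.

### Packing

**Lemma 10.** Suppose an integral network of size $s$ computes $\sum_{j=1}^m\rho(y_j+g_j(x))$. Then for some $A\subseteq[m]$, an integral network on $x$ of size at most $s-m-(m-|A|)$ has every $g_j$ with $j\in A$ in its lattice.

**Proof.** We remove the variables $y=y_j$ one at a time. The invariant is that the lattice contains the functions $g_i$ acquired so far, and contains the sum of the remaining terms plus some function of $x$.

Let $y\to+\infty$, or let $y\to-\infty$. By induction over the neurons, every lattice member is eventually $\alpha y+f$, where $\alpha$ is a constant and $f$ does not depend on $y$. A neuron whose preactivation has $\alpha\ne0$ is eventually zero or equal to its preactivation. Deleting these neurons leaves an integral network without $y$ whose lattice contains all the functions $f$. Both limits preserve the invariant.

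Some neuron has a nonzero weight from $y$. After a flip, the first such neuron is $\nu=\rho(\alpha y+u)$, with $\alpha>0$ and $u$ independent of $y$. Both limits delete it.

Suppose another neuron has weights $(\beta,\beta')\ne(0,0)$ from $(y,\nu)$. The first such neuron has a preactivation with limiting slopes $\beta$ and $\beta+\alpha\beta'$. These are not both zero, so one of the limits deletes two neurons.

Otherwise, $\rho(y+g_j)=\beta y+\beta'\nu+u'$ for some integers $\beta,\beta'$ and some $u'$ independent of $y$. Comparing the kinks in $y$ gives $\alpha\beta'=1$ and $u=\alpha g_j$. So $\alpha=1$, and $g_j=u$ lies in the lattice. We delete one neuron and put $j$ in $A$. ∎

### The construction

Take $\psi,n,p$ as in Section 6. The real inputs are $t$, $c=(a,b)\in\mathbb R^n$, a vector $r$ described below, and a vector $u$. The coordinates of $u$ are $u_{01},u_{02}$ and $u_{i1},u_{i2},u_{i3}$ for $i\in[p]$. Put $u_{i4}=u_{i1}+u_{i2}-u_{i3}$, and define
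$$W=|t+u_{01}|+|t+u_{02}|-|t|,$$
$$P_i=\rho(t+u_{i1})+\rho(t+u_{i2})-\rho(t+u_{i3})-\rho(t+u_{i4}).$$
Let $\hat u(a)$ be given by $(u_{01},u_{02})=(2,-2)$ and $(u_{i1},u_{i2},u_{i3})=(a_i,-a_i,1-a_i)$. Extend $\psi$ to $\mathbb R^n$ using $\min$, $\max$ and $1-c_j$. With $M=24p+20$, put
$$\delta=\|u-\hat u(a)\|_1+\sum_j\min\{|c_j|,|c_j-1|\},\qquad f_0=3+\sum_ia_i+\psi(c)+M\delta .$$

The function $f_0$ has an integral network of polynomial size in which every neuron has a nonzero incoming weight or bias. Add a new input $r_j$ to the preactivation of its $j$th neuron. This changes the output by at most $M'\|r\|_1$, for an efficiently computable integer $M'$ of polynomial bit length. Add $M'\|r\|_1$ to the output, using neurons $\rho(r_j)$, and call the resulting function $f$. Then $f\ge f_0$, with equality when $r=0$.

For $\theta\in\mathbb R^p$, put
$$v_\theta=W+\theta\cdot P-f.$$
A *code* is a point with $c$ Boolean, $u=\hat u(a)$, $r=0$ and $|t|\le1$. At a code, $W=4-|t|$ and $P_i=(2a_i-1)(1-|t|)$. Hence
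$$v_\theta=(1-|t|)\Bigl(1+\sum_i\theta_i(2a_i-1)\Bigr)-\sum_ia_i-\psi(a,b). \tag{4}$$

Call $\theta\in[0,1]^p$ *good* if $\|\theta-a\|_1+\psi(a,b)\ge1$ for all Boolean $(a,b)$. Every witness is good, and so is $\theta^*=(\frac12,\dots,\frac12)$. For good $\theta$, expression (4) is nonpositive at $t=0$ and at $|t|=1$, and hence at every code.

**Claim.** The function $h=\rho(v_\theta)$ is the same for all good $\theta$.

It suffices to show that $v_\theta\le0$ wherever $P\ne0$. At any point, round $c$ to a nearest Boolean vector and replace $u$ by the corresponding $\hat u$. Each $u_{ij}$ moves by at most $3\delta$, and the original value of $f$ exceeds its code value by at least $(M-2)\delta$. If $P\ne0$, then $|t|\le1+3\delta$, so moving $t$ by at most $3\delta$ and setting $r=0$ reaches a code. These moves change $W+\theta\cdot P$ by at most $(18+24p)\delta=(M-2)\delta$. The claim follows.

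Let $g_1,\dots,g_m$ list the *hinges* $\rho(t)$ and $\rho(t+u_{ij})$, followed by the neurons of $f$. The target is
$$F=\sum_{j\le m}\rho(y_j+g_j)+\rho(y'+h)+\rho(y''+h),$$
supplied as the network of size $2m+3$ that computes $h$ as $\rho(v_{\theta^*})$. The bound is $2m+3$ hidden neurons plus the output. The multiset consists of the nonzero parameters of the same network with $\theta=\mathbf1$. These are all integers.

If a witness exists, using it as $\theta$ gives a network for $F$ within the bound that uses a submultiset of the supplied numbers.

### Soundness

Suppose some integral network of size at most $2m+3$ computes $F$. We show that a witness exists. Let $V$ be the real span of $1$, the inputs $t,u,c,r$, and $g_1,\dots,g_m$.

*Independence.* The $g_j$ are linearly independent modulo affine functions. Along a generic line in direction $t$, the hinges have distinct kinks and the neurons of $f$ are constant. The neurons of $f$ come in pairs $\rho(r_j),\rho(r_j+q_j)$, and by induction $q_j$ is not identically zero. Along a line in direction $r_j$ on which $q_j\ne0$, this pair has two distinct kinks and all earlier neurons are constant.

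Put $\mu=\max_{i,j}|u_{ij}|$ and $\Omega_\pm=\{\pm t\ge\mu\}$. On each of these two regions, every member of $V$ is affine in $t$ with a constant slope. Also $P=0$ there, so
$$h=\rho(v_0),\qquad v_0=\pm(t+u_{01}+u_{02})-f .$$
At $t=\pm\mu$ we have $v_0\le(2+6\delta)-(3+(M-2)\delta)<0$. So $h$ has a kink in the interior of every half-line $\{\pm t\ge\mu\}$, and $h\notin V$.

*A member of $V$ that vanishes on $\Omega_+\cup\Omega_-$ is a combination of the $P_i$.* All hinges vanish on $\Omega_-$, so its non-hinge part, which is affine in $t$, vanishes identically. On $\Omega_+$, its hinge coefficients then give a linear relation among the forms $t$ and $t+u_{ij}$. These relations are spanned by the coefficient vectors of the $P_i$.

*Unpacking.* Apply Lemma 10, and restore each missing $g_j$ in order, at the cost of one neuron. The resulting size is at most $m+1$ minus the number of missing copies of $h$. It is at least $m$ by independence, so at most one copy is missing. We obtain an integral network of size at most $m+1$ whose lattice $\mathcal L$ contains $g_1,\dots,g_m$ and $h$. By counting dimensions, its neurons are independent modulo affine functions, and $\mathcal L$ spans $V\oplus\mathbb Rh$.

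*The extra neuron.* Let $\rho(q)$ be the first neuron outside $V$. Then $q\in V$, and $\rho(q)=\lambda h+v'$ with $\lambda\ne0$ and $v'\in V$. Comparing kinks on the half-lines gives $\lambda>0$ and $q=\epsilon_\pm\lambda v_0$ on $\Omega_\pm$, for two signs $\epsilon_\pm$.

The expressions for a member of $V$ on $\Omega_+$ and on $\Omega_-$ differ by a linear function of $(t,u)$. Opposite signs would make this difference $\pm2\lambda f$. That is not linear, since $f\ge3$ everywhere. So the signs agree, and after a flip both are positive.

Now $q-\lambda v_0$ and $v'$ vanish on both regions. Hence $q=\lambda v_\theta$ and $v'=\eta\cdot P$ for some $\theta,\eta\in\mathbb R^p$. At the codes with $t=0$ we have $h=0$, and $P$ takes every value in $\{-1,1\}^p$. Since $\rho(q)\ge0$, this forces $\eta=0$. Thus $\rho(q)=\lambda h$ and $h=\rho(v_\theta)$.

*Integrality.* Since $h\in\mathcal L$ and the neurons are independent, $1/\lambda$ is an integer. Therefore $\theta\cdot P=q/\lambda-v_0$ lies in $\mathcal L$ and takes integer values at integer points. Evaluate it where $(u_{i1},u_{i2})=(1,-1)$ and all other inputs are $0$. This shows that $\theta_i\in\mathbb Z$.

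Set $a_i=1$ if $\theta_i\ge1$, and $a_i=0$ otherwise. Then $\sum_i\theta_i(2a_i-1)\ge\sum_ia_i$. For every Boolean $b$, the code for $(a,b)$ with $t=0$ has $h=0$, so (4) gives
$$0\ge v_\theta\ge1-\psi(a,b).$$
Hence $a$ is a witness. ∎
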